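\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsthm,mathtools,amssymb,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\jp}[1]{\langle#1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bL}{\mathbb L}
\newcommand{\bp}{\mathbf p}
\newcommand{\be}{\mathbf e}
\newcommand{\oo}{\mathfrak o}
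\newcommand{\fp}{\operatorname{f.p.}}

\begin{document}
\title[Smooth non-quantized Type II blow-up for 3D NLS]{Smooth non-quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B44 (primary), 35Q55, 35B33}

\begin{abstract}
We study type II blow-up for the focusing quintic Schr\"odinger equation on $\R^3$. Kim recently constructed smooth radial solutions that concentrate a ground state at the quantized rates $(T-t)^{2L}$, whereas Schmid's continuum of rates was obtained only in finite regularity. We show that smoothness does not force quantization. For every real $\nu>3$, there are axially symmetric data in $H^\infty$ whose solutions concentrate a single ground state at the rate $(T-t)^\nu$.

The bubble follows a zero of a smooth background, which reaches the origin like $\xi_0\sqrt{T-t}$, and the exponent $\nu$ is selected by the free parameter $\xi_0$. This coupling creates a new instability at an intermediate scale. We compute the corresponding modes and show that they and the usual unstable modes of the ground state are the only obstructions to an energy estimate.
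\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the focusing energy-critical nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+|u|^4u=0,\qquad u(0)=u_0,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
It is locally well-posed in $\dot H^1$ \cite{CW}. It conserves the energy $\int\frac12|\nabla u|^2-\frac16|u|^6$ and, for $H^1$ data, the mass and momentum. The energy and the $\dot H^1$ norm are invariant under translations, phase rotations and the scaling $u\mapsto\lambda^{-1/2}u(t/\lambda^2,x/\lambda)$.

The \emph{ground state}
\[
W(x)\coloneqq(1+|x|^2/3)^{-1/2},\qquad -\Delta W=W^5,
\]
is the threshold for scattering; see \cite{KM} for radial data and \cite{SZ,CH} for general data. The radial dynamics at and slightly above its energy are described in \cite{DM,NR}. Above the threshold a solution may blow up while staying bounded in $\dot H^1$. This is called \emph{type II} blow-up.

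Ortoleva and Perelman \cite{OP} constructed such solutions in infinite time. In finite time, Schmid \cite{Sch} found radial solutions in $\dot H^1\cap\dot H^2$ that concentrate $W$ at the scale $\lambda(t)=(T-t)^\nu$, for a continuum of exponents $\nu>\frac32$. Kim \cite{Kim} then constructed the first smooth examples. They are radial and have the \emph{quantized} rates $\lambda(t)\sim(T-t)^{2L}$, $L=1,2,\dots$, and \cite{Kim} leaves open which single-bubble rates are possible. These results fit a familiar picture, in which a continuum of rates is produced by rough data and smooth data select a discrete sequence.

We show that this picture is false for \eqref{NLS}, already for one bubble. Write $x=(x_1,x')$ and $H^\infty\coloneqq\bigcap_kH^k$. A function is \emph{axially symmetric} if it depends only on $(x_1,|x'|)$. Set $W_{\lambda,X}(x)\coloneqq\lambda^{-1/2}W((x-Xe_1)/\lambda)$.

\begin{thm}[Smooth blow-up with a continuum of rates]\label{main}
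Let $\nu>3$ be a real number. There is an unbounded set of $\xi_0>0$ such that, for any $\delta^*>0$, some axially symmetric $u_0\in H^\infty(\R^3)$ generates a solution $u$ of \eqref{NLS} with the following properties.
\begin{enumerate}
\item (Finite-time blow-up) $u\in C([0,T);H^\infty)$ blows up at a finite time $T$.
\item (Description of the blow-up) With
\[
\lambda(t)=(T-t)^\nu,\qquad X(t)=(\xi_0+o(1))\sqrt{T-t},
\]
for a smooth function $X$, we have $\sup_{0\le t<T}\|u(t)-W_{\lambda(t),X(t)}\|_{\dot H^1}<\delta^*$. There is $u^*\in H^1$ such that, as $t\to T$,
\[
u(t)\to u^*\ \text{ in }L^2,\qquad u(t)-W_{\lambda(t),X(t)}\to u^*\ \text{ in }\dot H^1 .
\]
\item (Asymptotic profile) $u^*$ is compactly supported, smooth away from $0$, and
\[
u^*(x)=ix_1^2+\tfrac14(\xi_0^2-2i)|x'|^2+o(|x|^2)\quad\text{as }x\to0 .
\]
\end{enumerate}
\end{thm}

\subsection{Discussion of the results}

\begin{rem}[Failure of quantization]
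Quantization of type II rates has been proved in some parabolic problems \cite{Miz}. For the Calogero--Moser derivative NLS, single-bubble blow-up was classified into quantized and faster exotic regimes in \cite{JKKK}. Theorem~\ref{main} shows that no such classification holds for smooth solutions of \eqref{NLS} without radial symmetry. The exponent is also not determined by the vanishing order of $u^*$: in \cite{Kim} the rate $(T-t)^{2L}$ comes with $u^*\sim|x|^{2L-1}$, while here $u^*$ vanishes to order two for every $\nu$.

The closest earlier result is due to Kadar \cite{Kad}, for the energy-critical wave equation. He obtained smooth solutions with a continuum of speeds by collapsing several solitons at one point and tuning their parameters. Our mechanism is different and needs only one bubble. To our knowledge, Theorem~\ref{main} gives the first smooth non-quantized polynomial type II rates for \eqref{NLS}.
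\end{rem}

\begin{rem}[Method and novelty]
We construct an approximate solution and correct it backward in time. For continua of rates this scheme goes back to Krieger, Schlag and Tataru \cite{KST}, and to \cite{OP,Sch} for \eqref{NLS}. Expansions in conormal spaces followed by an energy estimate are also used in \cite{Kad}. Our outer problem is a moving point interaction, whose Volterra formulation is due to Dell'Antonio, Figari and Teta \cite{DFT}.

The new ingredients are the guiding of the bubble by a zero of the background, and the linear estimate in the presence of the instability that this creates. The estimate uses only the classical facts in Lemma~\ref{spec}. In contrast with \cite{Sch,Kim}, it needs no information on embedded eigenvalues.
\end{rem}

\begin{rem}[Range of exponents]
The condition $\nu>3$ says that the quadratic background dominates the tail of the bubble at distance $\sqrt{T-t}$. We make no claim for $\nu\le3$, and we do not address the classification of smooth radial solutions.
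\end{rem}

\subsection{Strategy of the proof}
Put the blow-up time at $t=0$ and let $s=\sqrt{-t}$. Seen from the scale $s$, a bubble at $Xe_1$ is a point source $z(t)/|x-Xe_1|$ with $|z|^2=3\lambda$. The kernel of the linearized operator imposes two conditions on the regular part $u_{\rm reg}$ of the solution:
\begin{equation}\label{heur}
u_{\rm reg}(t,Xe_1)=0,\qquad \Re\big(\bar z\,\partial_1u_{\rm reg}(t,Xe_1)\big)=0 .
\end{equation}
For $X=0$ the first condition is a complex equation $\partial_t^{1/2}z=\text{smooth}$. Its solutions are smooth, which leads to $z\sim|t|^L$ and to the rates of \cite{Kim}.

Now add a smooth background that equals $i(x_1^2+\xi_0^2t)$ on the axis. It vanishes at $x_1=\xi_0s$. If it is much larger than the field of the bubble, the second condition in \eqref{heur} forces $z$ to be almost real. The imaginary part of the first condition is then met by moving the bubble slightly off the zero. Only the real part remains. It is one real, homogeneous, scale-invariant equation for $z$, and its power solutions depend on $\xi_0$. In Section~\ref{sec:law} we show that $z\sim s^\nu$ is a solution for suitable $\xi_0$. In Section~\ref{sec:profile} we complete it to an approximate solution $U$ with error $O(s^\infty)$ in every $H^k$.

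In Section~\ref{sec:lin} we study the linearized flow around $U$. The background couples the phase and translation modes through a large indefinite term in the energy. This produces a pair of hyperbolic modes with rate $\sim s^{1-\nu}$, which lies between $s^{-2}$ and $\lambda^{-2}$. We find them explicitly. Once they and the usual pair $\cY_\pm$ are controlled, the energy is coercive and the flow loses only a fixed power of $s$. This suffices to remove a flat error, and local smoothing shows that the correction is smooth (Section~\ref{sec:proof}).

\section{Notation and preliminaries}

\subsection{Notation}
All functions are axially symmetric. We use the real inner product $(f,g)\coloneqq\Re\int_{\R^3}f\bar g$. We fix a smooth radial cutoff $0\le\chi\le1$ with $\chi=1$ on the unit ball and $\chi=0$ outside the ball of radius $2$. Let
\[
F(u)\coloneqq|u|^4u,\qquad \Psi(u)\coloneqq i\partial_tu+\Delta u+F(u),\qquad \Lambda\coloneqq\tfrac12+x\cdot\nabla,
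\]
and let $F',F''$ be the real derivatives of $F$. The operator $H\coloneqq-\Delta-F'(W)$ acts as $H_+=-\Delta-5W^4$ on real parts and as $H_-=-\Delta-W^4$ on imaginary parts. We recall that $\Lambda W=W^3-\frac12W$ and $\int W^5=4\pi\sqrt3$. The class $S^\sigma$ consists of the smooth $f$ with $|\nabla^nf(Y)|\lesssim_n\jp Y^{\sigma-n}$ for all $n$.

To \emph{sum asymptotically} a sequence of terms that vanish to increasing order in some variable means to apply Borel's construction: the $n$-th term is cut off to a sufficiently small neighborhood of the zero set of that variable.

\subsection{The linearized operator}
The next two lemmas are known. For the first see \cite{Rey,BE,DM}, and for the second \cite{McO}.

\begin{lem}\label{spec}
The kernel of $H$ on axially symmetric $\dot H^1$ is $\mathcal K\coloneqq\operatorname{span}_\R\{\Lambda W,iW,\partial_1W\}$. If $f$ is $\dot H^1$-orthogonal to $\mathcal K$ and to $W$, then $(Hf,f)\gtrsim\|\nabla f\|_{L^2}^2$. There are $e_0>0$ and radial Schwartz functions $\cY_\pm$ with
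\[
H\cY_\pm=\pm e_0\,i\cY_\pm,\qquad (H\cY_+,\cY_-)=-1 .
\]
\end{lem}

\begin{lem}\label{newton}
Let $\sigma>-1$ be non-integer.
\begin{enumerate}
\item $\Delta:S^\sigma\to S^{\sigma-2}$ has a continuous linear right inverse.
\item Let $f$ be compactly supported with $|\nabla^nf|\lesssim_n|y|^{\sigma-n}$. Subtract from its Newtonian potential the Taylor polynomial at $0$ of degree $<\sigma+2$. The result $k$ satisfies $\Delta k=f$ and $|\nabla^nk|\lesssim_n|y|^{\sigma+2-n}$ on bounded sets.
\end{enumerate}
\end{lem}

\begin{lem}[Inversion of $H$]\label{inv}
There is a continuous real-linear right inverse $H^{-1}:S^{-7/8}\to S^{9/8}$. If $e\in S^{-3}$ is radial or purely imaginary, then $Hf=e$ has a solution $f\in S^0$.
\end{lem}
\begin{proof}
Lemma~\ref{newton}(1) reduces the first claim to $e\in S^{-23/8}\subset L^{6/5}$. For affine $\ell$ we have $H\ell\in S^{-3}$, and $(H\ell,K)=(\ell,\Delta K)$ for $K\in\mathcal K$. The matrix of these pairings between $\ell=1,i,Y_1$ and $K=\Lambda W,iW,\partial_1W$ is diagonal, with entries $2\pi\sqrt3,-4\pi\sqrt3,4\pi\sqrt3$. After subtracting some $H\ell$, we may thus assume $e\perp\mathcal K$. The Fredholm alternative gives a solution in $\dot H^1$, and elliptic estimates put it in $S^0$. In the second claim $e\perp\partial_1W$, so $\ell$ is constant.
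\end{proof}

By the second claim, there are functions $T_1,T_2$ and a real function $Z$ such that
\begin{equation}\label{TZ}
\begin{gathered}
HT_1=i\Lambda W,\qquad HT_2=W,\qquad H_-Z=0,\\
T_1-\tfrac{i\sqrt3}4\jp Y,\quad T_2+\tfrac{\sqrt3}2\jp Y,\quad Z-Y_1\ \in S^0 .
\end{gathered}
\end{equation}
Since $H_-\partial_1W=\partial_1(W^4)W$ and $\partial_1W=-\sqrt3\,Y_1|Y|^{-3}+O(|Y|^{-4})$, Green's formula on large balls gives
\begin{equation}\label{Zid}
\int\partial_1(W^4)\,WZ=-4\pi\sqrt3 .
\end{equation}

\section{Formal modulation law}\label{sec:law}

\subsection{Self-similar variables}
Fix $\nu>3$. Let $m\coloneqq\nu-\frac12>\frac52$, and choose
\[
0<\delta\le\tfrac1{10}\min\{m-\tfrac52,1\},\qquad m-\delta\notin\tfrac12+\mathbb Z .
\]
We work on $t<0$. Given a real function $\xi(s)$, set
\[
s=\sqrt{-t},\quad X=s\xi,\quad y=\frac{x-Xe_1}s,\quad u=s^{-1/2}w(s,y),\quad D=s\partial_s,\quad v=\xi+D\xi .
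\]
Then
\begin{equation}\label{ss}
s^{5/2}\Psi(u)=\cL_vw+F(w),\qquad \cL_v\coloneqq\Delta-\tfrac i2(D-\Lambda-v\partial_1).
\end{equation}
A Galilean phase removes the transport term:
\begin{equation}\label{gauge}
e^{ivy_1/4}\cL_v\,e^{-ivy_1/4}=\Delta+\mathcal R_v+\tfrac18(v-Dv)y_1,\qquad \mathcal R_v\coloneqq-\tfrac i2(D-\Lambda)+\tfrac{v^2}{16}.
\end{equation}
In this section $\xi=v=\xi_0>0$ is constant. We write $\cL\coloneqq\cL_{\xi_0}$.

Let $\rho\coloneqq s\jp y$, $\mu_0\coloneqq s^{2m}$ and $d\coloneqq(\mu_0^2+|y|^2)^{1/2}$. For a weight $A$, we write
\[
f=\cO(A)\quad\text{if}\quad |D^j\nabla_y^nf|\lesssim_{j,n}A\,d^{-n}\ \text{ for all }j,n .
\]
We write $f=\cO_0(A)$ if the same holds for $y\ne0$ with $|y|$ in place of $d$. Functions are only considered for small $\rho$, and are cut off when a global definition is needed. We abbreviate $\chi=\chi(y)$.

Polynomial solutions can be prescribed on the axis. Given a polynomial $B_0(t,x_1)$, define $\mathfrak B=\sum_{n=0}^KB_n(t,x_1)|x'|^{2n}$ by
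\begin{equation}\label{rec}
4(n+1)^2B_{n+1}=-(i\partial_t+\partial_1^2)B_n-F_n ,
\end{equation}
where $F_n$ is the coefficient of $|x'|^{2n}$ in $F(\mathfrak B)$. It involves only $B_0,\dots,B_n$. The polynomial $\Psi(\mathfrak B)$ is then divisible by $|x'|^{2K}$. If we drop $F_n$ and take $B_0=x_1^j$, the recursion terminates. It gives a parabolically homogeneous solution $P_j$ of the free equation that equals $x_1^j$ on the axis.

\subsection{The outer problem}
For $e$ supported in a region $\rho\le C$, let $\Theta[e]$ be the solution of $\cL\Theta=e$ that vanishes for large $s$. In the variables $(t,x)$ it is the forward Duhamel integral.

\begin{lem}\label{outer}
Let $\sigma\in\{\frac14,\frac34\}$, let $a>1$ with $a\notin\frac12+\mathbb Z$, and let $e=\cO_0(\rho^a\jp y^{\sigma-3/2}|y|^{-\sigma})$. Then
\begin{equation}\label{outerdec}
\Theta[e]=s^{1/2}P(t,x)+\chi\,(\vartheta_0+\vartheta_1y_1)+h^\flat ,
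\end{equation}
where $P$ is a polynomial solution of the free equation, $\vartheta_0(s),\vartheta_1(s)=\cO(s^a)$, and $h^\flat=\cO_0(\rho^a\jp y^{\sigma-5/2}|y|^{2-\sigma})$.
\end{lem}
\begin{proof}
\textbf{Step 1.} We remove the singularity at $y=0$. By Lemma~\ref{newton}(2), $k_0\coloneqq\chi\Delta^{-1}(\chi e)$ is $\cO_0(s^a|y|^{2-\sigma})$. The operator $\cL-\Delta$ lowers the vanishing order at $y=0$ by at most one. Hence $e-\cL k_0=\cO_0(s^a|y|^{1-\sigma})$ on $|y|\le1$. We repeat this and sum asymptotically in $y$. We obtain $k=\cO_0(s^a|y|^{2-\sigma})$, supported in $|y|\le2$, such that $e-\cL k$ vanishes to infinite order at $y=0$. We put $k$ into $h^\flat$, and may now assume $|D^j\nabla^ne|\lesssim\rho^a\jp y^{-3/2-n}$.

\textbf{Step 2.} Let $a_*=a-\frac12$. The source $f=s^{-5/2}e$ satisfies
\[
|(t\partial_t)^j\nabla_x^nf|\lesssim s^{-1}\rho^{a_*-1-n},\qquad \rho\sim(|t|+|x|^2)^{1/2}.
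\]
Split it dyadically in $(|t|+|x|^2)^{1/2}$. The forward solution becomes
\[
\textstyle\sum_{l\ge l_0}2^{-la_*}u_l(4^lt,2^lx).
\]
Here $u_l$ is the forward solution for a source that is supported in $\frac14\le|t|+|x|^2\le4$ and is bounded by $C|t|^{-1/2}$, together with its derivatives $(t\partial_t)^j\nabla^n$. Thus $u_l=0$ for $t<-4$, and $(t\partial_t)^ju_l$ is bounded in the Schwartz class, uniformly in $t$ and $l$.

Near the origin $u_l$ solves the free equation, so it is uniformly smooth up to $t=0$. Its Taylor polynomial $p_l$ of parabolic degree $<a_*$ is a free solution. The series $P=\sum_l2^{-la_*}p_l(4^lt,2^lx)$ converges. Applying $(t\partial_t)^j\nabla_x^n$ to the $l$-th term of the difference gives at most
\[
C2^{-la_*}\rho^{-n}\min\{(2^l\rho)^{\lceil a_*\rceil},(2^l\rho)^{\lfloor a_*\rfloor}\}.
\]
Since $a_*\notin\mathbb Z$, the sum over $l$ is $O(\rho^{a_*-n})$. In other words,
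\[
|D^j\nabla_y^n(\Theta-s^{1/2}P)|\lesssim\rho^a\jp y^{-1/2-n}.
\]
Taylor expansion at $y=0$ gives \eqref{outerdec}. The transverse gradient vanishes by symmetry.
\end{proof}

Let $\mathcal J$ be the real span of the functions $s^{j+1/2}$, $j\ge0$. We write $\phi_1\equiv\phi_2$ if $\phi_1-\phi_2\in\mathcal J+\cO(s^N)$ for every $N$. In \eqref{outerdec} we have $\Re\Theta[e](\cdot,0)\equiv\Re\vartheta_0$.

\begin{lem}\label{outer2}
In Lemma~\ref{outer}, assume that $\Re\Theta[e](\cdot,0)\equiv0$. Then there are a real $c=\cO(s^a)$, a complex $b=\cO(s^a)$, and $h^\flat$ with the same bound as before, such that
\[
\cL\big[\chi\,(ic+by_1)+h^\flat\big]=e+e^\natural ,
\]
where $e^\natural=\cO(s^{a+1})$ is supported in $|y|\le2$.
\end{lem}
\begin{proof}
We have $\Re\vartheta_0=Cs^{j+1/2}+\cO(s^{a+1})$, where $a<j+\frac12<a+1$. The function $s^{1/2}P_j$ is annihilated by $\cL$, equals $\xi_0^js^{j+1/2}$ at $y=0$, and has the form of the last two terms of \eqref{outerdec}. Subtract from $\Theta[e]$ the term $s^{1/2}P$ and a multiple of $s^{1/2}P_j$. Then discard what is left of $\chi\Re\vartheta_0$.
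\end{proof}

\subsection{The field of a moving point source}
Let $r=\cO(s^a)$, $a>1$, be real and supported in $s\le1$. Set
\[
G[r]\coloneqq\sqrt3\,\chi e^{-i\xi_0y_1/4}\Big(\frac r{|y|}+r_1|y|\Big),\qquad r_1\coloneqq\tfrac i4(D+\tfrac12)r-\tfrac{\xi_0^2}{32}r .
\]
By \eqref{gauge}, $\cL G[r]=-4\pi\sqrt3\,r\,\delta_{y=0}+G^\flat[r]$, where $G^\flat[r]=\cO_0(s^a)$ is supported in $|y|\le2$. With $\omega\coloneqq\xi_0^2/4$, define
\[
\cM r(s)\coloneqq\fp\int_0^\infty r(se^\ell)K(\ell)\,d\ell,\qquad
K(\ell)\coloneqq\sqrt{\tfrac3\pi}\,\frac{e^{5\ell/2}\cos\big(\omega\tanh\frac\ell2-\frac\pi4\big)}{(e^{2\ell}-1)^{3/2}},
\]
where $\fp$ is Hadamard's finite part.

\begin{lem}\label{trace}
We have $\Re\Theta[-G^\flat[r]](s,0)=\cM r(s)$.
\end{lem}
\begin{proof}
The function $u=s^{-1/2}(G[r]+\Theta[-G^\flat[r]])$ is the forward solution of $(i\partial_t+\Delta)u=-4\pi z(t)\delta_{X(t)e_1}$, with $z=\sqrt3s^{1/2}r$. Hence
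\[
u(t,x)=(4\pi i)^{-1/2}\int_0^\infty z(t-\tau)\,\tau^{-3/2}e^{i|x-X(t-\tau)e_1|^2/4\tau}\,d\tau .
\]
Take $x=(X(t),x')$. We have $(4\pi i)^{-1/2}\int_0^\infty\tau^{-3/2}e^{i|x'|^2/4\tau}d\tau=|x'|^{-1}$, and $s^{-1/2}G[r]-z/|x'|\to0$ as $x'\to0$. Therefore
\[
\Theta[-G^\flat[r]](s,0)=s^{1/2}(4\pi i)^{-1/2}\fp\int_0^\infty z(t-\tau)\,\tau^{-3/2}e^{i(X(t)-X(t-\tau))^2/4\tau}\,d\tau .
\]
Substitute $\tau=s^2(e^{2\ell}-1)$. The phase becomes $\omega\tanh\frac\ell2$, and the finite part is unchanged because only half-integer powers occur. It remains to take real parts.
\end{proof}

The modulation law is $\cM r\equiv0$. The next lemma solves it and inverts $\cM$.

\begin{prop}[Modulation law]\label{law}\leavevmode
\begin{enumerate}
\item For an unbounded set of $\xi_0>0$, we have $\cM(\chi(2s)s^m)\equiv0$.
\item Let $1<a'<a$ and let $\phi=\cO(s^a)$ be real. There is a real $r=\cO(s^{a'})$, supported in $s\le1$, with $\cM r\equiv\phi$.
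\end{enumerate}
\end{prop}
\begin{proof}
Let $M(\zeta)\coloneqq\fp\int_0^\infty e^{\zeta\ell}K(\ell)d\ell$ for $\Re\zeta<\frac12$, so that $\cM s^\zeta=M(\zeta)s^\zeta$. For large $\ell$, $e^{\ell/2}K(\ell)$ is an analytic function of $e^{-\ell}$. So $M$ extends meromorphically, with at most simple poles at $\frac12,\frac32,\dots$. Near $0$, $\ell^{3/2}K(\ell)$ is smooth and nonzero. So in vertical strips, for large $|\Im\zeta|$, $M$ is an elliptic symbol of order $\frac12$.

Let $\hat r(\zeta)=\int_0^\infty r(s)s^{-\zeta}\frac{ds}s$. Then $\cM r=\frac1{2\pi i}\int M\hat r\,s^\zeta d\zeta$ along a line $\Re\zeta<\frac12$. When the line moves to the right, the poles of $M$ contribute elements of $\mathcal J$.

(1) The transform of $\chi(2s)s^m$ has only one pole, which is simple and located at $m$. We claim that it suffices to make the entire function $M(\zeta)/\Gamma(\frac12-\zeta)$ vanish at $\zeta=m$. Indeed, if $\nu\notin\mathbb Z$, then $M(m)=0$ and there is no residue at $m$. If $\nu\in\mathbb Z$, then $M$ is regular at $m$, and the residue is a multiple of $s^m\in\mathcal J$.

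The substitution $\sigma=\tanh\frac\ell2$ shows that the value at $m$ is a positive constant times
\[
I(\omega)\coloneqq\fp\int_0^1(1+\sigma)^{\nu+1}\,\frac{(1-\sigma)^{-\nu}}{\Gamma(1-\nu)}\,\sigma^{-3/2}\cos(\omega\sigma-\tfrac\pi4)\,d\sigma .
\]
Here $x_+^{-\nu}/\Gamma(1-\nu)$ is the usual entire family of distributions, with Fourier transform $(i\omega)^{\nu-1}$. As $\omega\to\infty$, the endpoint $\sigma=0$ contributes $O(\omega^{1/2})$, and the endpoint $\sigma=1$ dominates:
\[
I(\omega)=2^{\nu+1}\omega^{\nu-1}\big(\cos(\omega+\tfrac{\pi\nu}2-\tfrac{3\pi}4)+o(1)\big).
\]
Thus the continuous real function $I$ has arbitrarily large zeros.

(2) We may assume that $\phi$ is supported in $s\le1$. Increasing $a'$, we may assume that $M$ has no zero or pole on $\Re\zeta=a'$. Define $r_*$ by $\hat r_*=\hat\phi/M$ on this line. Then $r_*$ is real, and $s^{-a'}r_*$ is a Schwartz function of $\log s$. Let $r=\chi(2s)r_*$ and $r'=r_*-r$. The functions $\hat r$ and $\hat r'$ are holomorphic on $\Re\zeta<a'$ and $\Re\zeta>a'$ respectively, and decay rapidly on vertical lines. Hence
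\[
\cM r\equiv\frac1{2\pi i}\int_{\Re\zeta=a'}M\hat r\,s^\zeta d\zeta=\phi-\frac1{2\pi i}\int_{\Re\zeta=a'}M\hat r'\,s^\zeta d\zeta\equiv\phi .\qedhere
\]
\end{proof}

From now on $\xi_0$ is fixed as in Proposition~\ref{law}(1).

\section{Modified profiles}\label{sec:profile}

\subsection{The linear problem}
Define the spaces of errors and of corrections by
\begin{align*}
\cE^a&\coloneqq\{e=\cO(\rho^a\jp y^{-3/4}d^{-3/4})\},\\
\cW^a&\coloneqq\{h=\cO(\rho^a\jp y^{-7/4}d^{5/4}):\ \cL h\in\cE^a\}.
\end{align*}
Let $\cP^a$ consist of the tuples $\bp=(r,c,b,h)$ with $h\in\cW^a$ and $r(s),c(s),b(s)=\cO(s^a)$, where $r,c$ are real and $b$ is complex. These spaces admit asymptotic summation in $\rho$ (in $s$ for $r,c,b$). For $\cW^a$ this uses $(D-y\cdot\nabla)\rho=\rho\jp y^{-2}$. With $Q_0\coloneqq\mu_0^{-1/2}W(y/\mu_0)$, set
\[
\bL\bp\coloneqq\cL\big[\chi\,(ic+by_1)+h\big]+F'(Q_0)h+(1-\chi(y/\mu_0))G^\flat[r].
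\]

\begin{lem}\label{solve}\leavevmode
\begin{enumerate}
\item There is $\bp_0=(s^m,c_0,b_0,h_0)\in\cP^{m-\delta}$ with $\bL\bp_0\in\cE^{m+2\delta}$ and $\mu_0^2d^{-4}h_0\in\cE^{m+2\delta}$.
\item For $a\ge m$ and $e\in\cE^a$, there is $\bp\in\cP^{a-\delta/2}$ with $\bL\bp-e\in\cE^{a+\delta}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Lemma~\ref{trace} and Proposition~\ref{law}(1), Lemma~\ref{outer2} applies to $-G^\flat[\chi(2s)s^m]$, with $a=m-\delta$ and $\sigma=\frac14$. It gives $c_0,b_0,h^\flat$, and we set $h_0=(1-\chi(y/\mu_0))h^\flat$. Then $\bL\bp_0$ is the sum of $e^\natural$, of $F'(Q_0)h_0$, and of a smooth function $\cO(s^{m-\delta}d^{-1/4})$ supported in $|y|\le2\mu_0$. Since $F'(Q_0)=\cO(\mu_0^2d^{-4})$, the last two terms lie in $\cE^{2m-\delta}$, as does $\mu_0^2d^{-4}h_0$.

(2) Choose $a-\frac\delta2<a'<a''<a$ outside $\frac12+\mathbb Z$. By Lemma~\ref{outer} with $\sigma=\frac34$, $\Re\Theta[e](\cdot,0)\equiv\phi$ for some $\phi=\cO(s^{a''})$. Take $r=\cO(s^{a'})$ with $\cM r\equiv-\phi$. Lemma~\ref{outer2}, applied to $e-G^\flat[r]$, gives $c,b,h^\flat$. Let $h_1=(1-\chi(y/\mu_0))h^\flat\in\cW^{a'}$. As in (1),
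\[
\bL(r,c,b,h_1)-e\in\chi e_1+\cE^{a'+1},\qquad e_1=\cO(s^{a'}\mu_0^2d^{-11/4})\ \text{ on }|y|\le2 .
\]
As a function of $Y=y/\mu_0$, $\mu_0^2\chi e_1$ is of size $s^{a'}\mu_0^{5/4}$ in $S^{-7/8}$, together with its $D$-derivatives. By Lemma~\ref{inv},
\[
h_2\coloneqq\chi\cdot\big(H^{-1}(\mu_0^2\chi e_1)\big)(y/\mu_0)=\cO(s^{a'}\mu_0^{1/8}d^{9/8}),
\]
and $h_2\in\cW^{a'}$. Moreover, $(\cL+F'(Q_0))h_2+\chi e_1$ is supported in $|y|\le2$ and is $\cO(s^{a'}\mu_0^{1/8})$. It thus belongs to $\cE^{a'+m/4}$, and $\bp=(r,c,b,h_1+h_2)$ has the required property.
\end{proof}

\subsection{The ansatz}
Let $\mathfrak B$ be given by \eqref{rec} with $B_0=i(x_1^2+\xi_0^2t)$ and $K\ge m$. Let $\bp=(r,c,b,h)\in\bp_0+\cP^{m+\delta}$. We define the modulation parameters by
\begin{equation}\label{param}
\xi=(\xi_0^2-s^{-5/2}c)^{1/2},\qquad \beta e^{i\gamma}=2s^{5/2}\xi-ib,\qquad \mu=r^2,\qquad q=\beta\mu^{3/2},
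\end{equation}
with $\beta>0$ and $\gamma$ small. Since $m-\frac52-\delta\ge9\delta$,
\begin{equation}\label{sizes}
\xi-\xi_0,\ \gamma,\ \beta s^{-5/2}-2\xi_0=\cO(s^{9\delta}),\qquad \mu/\mu_0-1=\cO(s^\delta).
\end{equation}
The variable $y$ now refers to this $\xi(s)$. For a function $f(Y)$, write $[f]\coloneqq\mu^{-1/2}e^{i\gamma}f(y/\mu)$. Set
\begin{gather*}
n_1\coloneqq\tfrac12+Dr/r,\qquad n_2\coloneqq\tfrac12D\gamma+\tfrac1{16}v^2,\qquad Q\coloneqq[W],\qquad \mathsf T\coloneqq\mu^2[n_1T_1+n_2T_2],\\
C\coloneqq\chi e^{-ivy_1/4}(Q+\mathsf T),\qquad B\coloneqq s^{1/2}\mathfrak B(t,Xe_1+sy).
\end{gather*}
The modified profile and its error are
\begin{equation}\label{ansatz}
w\coloneqq B+C+\chi\,(ic+by_1)+\chi\,[iq(Z-Y_1)]+h,\qquad \cN(\bp)\coloneqq\cL_vw+F(w).
\end{equation}
On the axis, $B=is^{5/2}((\xi+y_1)^2-\xi_0^2)$. The choice \eqref{param} makes the affine part of $B+ic+by_1$ equal to $i\beta e^{i\gamma}y_1=[iqY_1]$. Hence
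\begin{equation}\label{core}
w=C+[iqZ]+B^{(2)}+h,\qquad B^{(2)}=\cO(s^{5/2}d^2),\qquad\text{on }|y|\le1 .
\end{equation}

\begin{lem}\label{nonlin}
We have $\cN(\bp_0)\in\cE^{m+2\delta}$. If $\bp\in\bp_0+\cP^{m+\delta}$ and $\bp'\in\cP^a$ with $a\ge m+\delta$, then
\[
\cN(\bp+\bp')-\cN(\bp)-\bL\bp'\in\cE^{a+\delta}.
\]
\end{lem}
\begin{proof}
\textbf{Step 1.} We claim that
\begin{equation}\label{split}
\cN(\bp)=\bL\bp+(F'(Q)-F'(Q_0))h+\mathbf N(\bp),\qquad \mathbf N(\bp)\in\cE^{m+4\delta}.
\end{equation}
We call a term \emph{negligible} if it lies in $\cE^{m+4\delta}$. We use repeatedly that $\mu\lesssim d$.

\emph{The background.} By \eqref{ss}, $\cL_vB+F(B)=s^{5/2}\Psi(\mathfrak B)=\cO(\rho^{2K+5/2}\jp y^{-5/2})$, which is negligible.

\emph{The bubble.} We have $\mathcal R_vQ=[in_1\Lambda W+n_2W]$, so \eqref{TZ} gives $\Delta\mathsf T+F'(Q)\mathsf T=-\mathcal R_vQ$. Also $Q=\cO(s^md^{-1})$ and $\mathsf T=\cO(s^md)$. By \eqref{gauge}, on $|y|\le1$,
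\[
e^{ivy_1/4}\big(\cL_vC+F(C)\big)=\mathcal R_v\mathsf T+\tfrac18(v-Dv)y_1(Q+\mathsf T)+\cO(s^m\mu^2d^{-1})=\cO(s^m).
\]
For $\mu_0\le|y|\le2$, \eqref{TZ} and \eqref{sizes} give
\[
Q=\sqrt3e^{i\gamma}r|y|^{-1}+\cO(s^m\mu^2d^{-3}),\qquad \mathsf T=\sqrt3\,r_1|y|+\cO(s^m\mu+s^{m+9\delta}d).
\]
Comparing with the same computation for $G[r]$, we obtain on $|y|\le2$
\[
\cL_vC+F(C)-(1-\chi(y/\mu_0))G^\flat[r]=\cO\big(s^m(\mu/d)^{3/4}+s^{m+9\delta}\big).
\]
This is negligible.

\emph{The regular part.} The term $(\cL_v-\cL)[\chi(ic+by_1)+h]$ is $\frac i2(v-\xi_0)\partial_1[\chi(ic+by_1)+h]$. It lies in $\cE^{m+8\delta}$.

\emph{The dipole.} Since $H(iZ)=0$ and $Z-Y_1\in S^0$,
\[
\cL_v\big(\chi[iq(Z-Y_1)]\big)=-\chi F'(Q)[iqZ]+\cO(s^{5/2}\mu d^{-1}).
\]
The last term is supported in $|y|\le2$ and is negligible.

\emph{The interaction.} On $|y|\le1$, let $w_2=w-C$. Then $w_2=\cO(s^{5/2}d)$ by \eqref{core}, $w_2-B=\cO(s^{m-\delta})$, and $C-Q=\cO(s^m)$. Expanding the polynomial $F$, we get
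\begin{align*}
F(w)-F(C)-F(B)&=F'(C)w_2+\big(F(w_2)-F(B)\big)+\cO(s^{3m+5}d^{-1}+s^{m+10})\\
&=F'(Q)\big([iqZ]+h\big)+\cO\big(s^{5/2}\mu^2d^{-2}+s^{3m+5}d^{-1}+s^{m+10-\delta}\big).
\end{align*}
The error is negligible, and $F'(Q)[iqZ]$ cancels with the dipole. On $|y|\ge1$, we have $B=\cO(\rho^{5/2}\jp y^{-1/2})$ and $w-B,\,C=\cO(\rho^{m-\delta}\jp y^{-1/2})$. There $F(w)-F(C)-F(B)$, $F'(Q)h$ and $\chi F'(Q)[iqZ]$ are all negligible. This proves \eqref{split}. With Lemma~\ref{solve}(1), it gives the first assertion.

\textbf{Step 2.} Each bound above is a product of bounds for the factors of an explicit expression. We differentiate along $\bp+\theta\bp'$, $0\le\theta\le1$.
\begin{itemize}
\item The $\theta$-derivative of $\log r$ is $\cO(s^{a-m})$.
\item Those of $\xi$, $\gamma$ and $\log\beta$ are $\cO(s^{a-5/2})\subset s^{a-m}\cO(s^{9\delta})$.
\item Those of $c,b,h$ are bounded by $\rho^{a-m}$ times the bounds used for $c,b,h$.
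\item The profiles and the remainders of their tails are symbols in $y/\mu$, so $\mu\partial_\mu$ preserves their bounds. Likewise $\partial_\xi$ preserves the bounds for $B$, $B^{(2)}$ and $\Psi(\mathfrak B)$.
\end{itemize}
Thus every bound gains the factor $\rho^{a-m}$, and $\partial_\theta\mathbf N\in\cE^{a+4\delta}$ uniformly in $\theta$.

For the middle term of \eqref{split}, we have $F'(Q)-F'(Q_0)=\cO(s^\delta\mu_0^2d^{-4})$ and $\partial_\theta F'(Q)=\cO(s^{a-m}\mu_0^2d^{-4})$. Also $\mu_0^2d^{-4}h\in\cE^{m+\delta}$, by Lemma~\ref{solve}(1) and $h-h_0\in\cW^{m+\delta}$. So the $\theta$-derivative of this term lies in $\cE^{a+\delta}$. Integration in $\theta$ completes the proof.
\end{proof}

\subsection{The approximate solution}
For $\rho_0>0$, let $\mathcal Z$ consist of the smooth functions on $[t_0,0)\times\R^3$ that are supported in $|x|\le2\rho_0$ and whose derivatives $(t\partial_t)^j\nabla_x^n$ are all $O((s+|x|)^N)$ for every $N$.

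\begin{prop}[Approximate solution]\label{approx}
There is $\bp\in\bp_0+\cP^{m+\delta}$ such that, for any small $\rho_0$ and $t_0<0$ close to $0$, there is a function $U$ with
\[
U-\chi(x/\rho_0)s^{-1/2}w\in s\mathcal Z,\qquad \Psi(U)\in s^N\mathcal Z\ \text{ for every }N .
\]
\end{prop}
\begin{proof}
Suppose $\cN(\bp)\in\cE^a$ with $a\ge m+2\delta$, as is the case for $\bp_0$. Lemma~\ref{solve}(2) gives $\bp'\in\cP^{a-\delta/2}$ with $\bL\bp'+\cN(\bp)\in\cE^{a+\delta}$. By Lemma~\ref{nonlin}, $\cN(\bp+\bp')\in\cE^{a+\delta/2}$. We iterate and sum asymptotically. By Lemma~\ref{nonlin} again, the resulting $\bp$ satisfies $\cN(\bp)\in\bigcap_a\cE^a$.

Let $U_0=\chi(x/\rho_0)s^{-1/2}w$. Since $d^{-1}\lesssim\rho^{-2m}$, we have $\Psi(U_0)\in s^{-1}\mathcal Z$, and each derivative $(t\partial_t)^j\nabla^nU_0$ is bounded by a power of $\rho^{-1}$. If $\Psi(U_n)\in s^{2n-1}\mathcal Z$, set
\[
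U_{n+1}=U_n-i\int_t^0\Psi(U_n)\,dt' .
\]
Then $U_{n+1}-U_n\in s^{2n+1}\mathcal Z$, and
\[
\Psi(U_{n+1})=\Delta(U_{n+1}-U_n)+F(U_{n+1})-F(U_n)\in s^{2n+1}\mathcal Z .
\]
Asymptotic summation in $s$ gives $U$.
\end{proof}

\section{Linearized flow and coercivity}\label{sec:lin}

We now solve, up to the blow-up time, the equation
\begin{equation}\label{lin}
i\partial_t\eps+\Delta\eps+F'(U)\eps=J .
\end{equation}
Let $\kappa\coloneqq q/\mu^2\sim s^{3-\nu}$. Note that $q^2=\beta^2\mu^3$ and $\kappa^2\mu=\beta^2$. Each of $\kappa^{-1},\beta,\mu,q$ is comparable to a positive power of $s$. We write $\oo$ for any quantity that is $O(s^{c_*})$, where $c_*\in(0,1)$ is a small constant depending only on $\nu$.

\subsection{Renormalization}
In this section $\lambda\coloneqq s\mu$, a dot denotes $\partial_t$, and
\[
Y=\frac y\mu,\qquad dS=\frac{dt}{\lambda^2},\qquad \varphi\coloneqq\chi\cdot\Big(\frac{\dot X(x_1-X)}2+\frac{\dot\lambda|x-Xe_1|^2}{4\lambda}\Big)=-\frac\chi4\,(vy_1+n_1|y|^2).
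\]
Thus $\mu^2dS=-2\,ds/s$. Write $\eps=\lambda^{-1/2}e^{i(\gamma+\varphi)}f(S,Y)$, and define $\widetilde U$ from $U$ in the same way. Then \eqref{lin} becomes
\begin{equation}\label{feq}
\partial_Sf=-i\cH f+\mathcal Bf-\lambda\dot\lambda f+\widetilde J,\qquad \widetilde J\coloneqq-i\lambda^{5/2}e^{-i(\gamma+\varphi)}J,
\end{equation}
where all spatial derivatives are now taken in $Y$, and
\begin{align*}
\cH&\coloneqq-\Delta-F'(\widetilde U)+V,& V&\coloneqq|\nabla\varphi|^2+\lambda^2(\dot\gamma+\partial_t\varphi|_x),\\
\mathcal B&\coloneqq\mathbf b\cdot\nabla+\tfrac12\operatorname{div}\mathbf b,&\mathbf b&\coloneqq\lambda\dot Xe_1+\lambda\dot\lambda Y-2\nabla\varphi .
\end{align*}
In these variables, a bound $\cO(A)$ persists under $\mu^{-2}\partial_S$ and gains $\jp Y^{-1}$ under $\nabla$. We have $\lambda\dot\lambda,V=\cO(\mu^2)$ and $\nabla V=\cO(\mu^3)$. The field $\mathbf b=\cO(\mu\jp y)$ vanishes on $|y|\le1$.

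By \eqref{core}, on $|y|\le1$,
\begin{equation}\label{phi}
\phi\coloneqq\widetilde U-W=iqZ+\cO(\mu^2\jp Y+q\mu\jp Y^2)=\cO(q\jp Y).
\end{equation}
Here we used $s^{-\delta}\lesssim\kappa^{1/4}$ to bound the contribution $\cO(s^{-\delta}\mu^{9/4}\jp Y^{5/4})$ of $h$ by a weighted geometric mean of the two error terms. On $|y|\ge1$ we have $\widetilde U=\cO(\mu^{1/2})$. Consequently, on all of $\R^3$,
\begin{equation}\label{pot}
\mathcal V\coloneqq\cH-H=-F''(W)(iqZ,\cdot)+\cO(\mu^2)=\cO(\mu^2+q\jp Y^{-2}).
\end{equation}

\subsection{The quadratic form}
For $f\in H^1$, write
\[
f=a_1\Lambda W+a_2iW+a_3\partial_1W+g,\qquad f^\natural\coloneqq f-a_3\partial_1W,
\]
with $g$ orthogonal to $\mathcal K$ in $\dot H^1$. We define
\begin{gather*}
\|f\|_0^2\coloneqq\|\nabla g\|_{L^2}^2+q^{1/2}a_2^2+q^{3/2}a_3^2,\qquad
\|f\|_*^2\coloneqq\|f\|_0^2+\mu a_1^2+\mu^2\int_{|y|\ge1}|f|^2dY,\\
\cQ(f,f')\coloneqq(Hg,g')+4\pi\sqrt3\,q\,(a_2a_3'+a_3a_2').
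\end{gather*}
The norm $\|\cdot\|_*$ is equivalent to the $H^1$ norm up to fixed powers of $s$. Since $q^{1/2}=\kappa^{1/2}\mu$, Hardy's inequality gives, for any fixed $\eta>0$,
\begin{equation}\label{hardy}
\mu\|f^\natural\|_{L^2}+\mu^{1/2}\|\nabla f^\natural\|_{L^2}\lesssim\|f\|_*,\qquad
\int_{|y|\ge\eta/2}\big(|\nabla f|^2+\mu^2|f|^2\big)\lesssim_\eta\|f\|_*^2 .
\end{equation}

\begin{lem}\label{form}
We have
\begin{gather*}
|(\cH f,f')-\cQ(f,f')|\lesssim\mu^2\|f^\natural\|_{L^2}\|f'^\natural\|_{L^2}+\oo\|f\|_*\|f'\|_*,\\
|((\partial_S\cH)f,f)|\lesssim\mu^2\|f\|_*^2 .
\end{gather*}
\end{lem}
\begin{proof}
Since $(Hf,f')=(Hg,g')$, we only need to study $\mathcal V$. By \eqref{pot} and Hardy's inequality,
\[
|(\mathcal Vf^\natural,f'^\natural)|\lesssim\mu^2\|f^\natural\|_{L^2}\|f'^\natural\|_{L^2}+q\mu^{-1}\|f\|_*\|f'\|_*,\qquad q\mu^{-1}=\oo .
\]

Next consider $a_3'(\mathcal V\partial_1W,f^\natural)$. The part $\cO(\mu^2)$ of $\mathcal V$ contributes at most
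\[
C|a_3'|\mu^2\int\jp Y^{-2}|f^\natural|\lesssim|a_3'|\mu^{3/2}|\log\mu|\,\|f\|_*\lesssim\kappa^{-3/4}|\log\mu|\,\|f\|_*\|f'\|_* .
\]
The other part gives $-qa_3'\,(i\partial_1(W^4)Z,f^\natural)$. By \eqref{Zid}, this equals
\[
4\pi\sqrt3\,qa_2a_3'+O(q|a_3'|\|\nabla g\|_{L^2})=4\pi\sqrt3\,qa_2a_3'+O(q^{1/4})\|f\|_*\|f'\|_* .
\]

It remains to show that
\begin{equation}\label{soft}
(\mathcal V\partial_1W,\partial_1W)=\cO(q\mu)=\cO(\kappa^{-1/2}q^{3/2}).
\end{equation}
Let $\chi_*=\chi(2y)$. The region $|y|\ge\frac12$ and the terms at least quadratic in $\phi$ contribute $\cO(\mu^3)$. Hence
\[
(\mathcal V\partial_1W,\partial_1W)=\int\chi_*\big(V-20W^3\Re\phi\big)(\partial_1W)^2+\cO(\mu^3).
\]
On $|y|\le1$, $\widetilde U$ solves $i\partial_S\widetilde U+\Delta\widetilde U+F(\widetilde U)-V\widetilde U+i\lambda\dot\lambda\widetilde U=\cO(s^\infty)$. By \eqref{phi}, the real part reads
\[
H_+\Re\phi=-VW+\cO\big(q\mu^2\jp Y+q^2\jp Y^{-1}+q^5\jp Y^5\big).
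\]
We also have $20W^3(\partial_1W)^2=H_+\partial_1^2W$, and we move $H_+$ onto $\Re\phi$. The commutator with $\chi_*$ and the error in the last display contribute $\cO(q\mu)$. Therefore
\[
(\mathcal V\partial_1W,\partial_1W)=\int\chi_*V\,\partial_1(W\partial_1W)+\cO(q\mu).
\]
As $\nabla(\chi_*V)=\cO(\mu^3)$, the integral is $\cO(\mu^3|\log\mu|)$. This proves \eqref{soft} and the first estimate.

The bounds \eqref{pot} and \eqref{soft} persist under $\mu^{-2}\partial_S$, and $\partial_Sq=\cO(\mu^2q)$. So the same computation gives the second estimate.
\end{proof}

\subsection{The hyperbolic modes}
Let $R\coloneqq\sqrt3/W=(3+|Y|^2)^{1/2}$ and $k\coloneqq e^{-i\pi/4}\sqrt q$. Define
\[
\Phi_+\coloneqq\Big(\partial_1+\frac k{\sqrt3}\Big)(We^{-kR})-\frac{2\Re k}{\sqrt3}W^3,\qquad \Phi_-(Y)\coloneqq-\overline{\Phi_+(-Y)},
\]
and set
\[
\be_1^\pm\coloneqq\cY_\pm,\quad \omega_1\coloneqq e_0,\qquad\be_2^\pm\coloneqq q^{-3/4}\Phi_\pm,\quad\omega_2\coloneqq q .
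\]

\begin{lem}\label{modes}
For $j=1,2$, we have $\|\be_j^\pm\|_*\lesssim1$ and $\mu\|(\be_j^\pm)^\natural\|_{L^2}=\oo$. Moreover,
\begin{equation}\label{eig}
\cQ(\be_j^\pm,f)=\pm\omega_j(i\be_j^\pm,f)+\oo\|f\|_*,
\end{equation}
and the same holds with $(\cH\be_j^\pm,f)$ on the left. Finally, $\cQ(\be_j^+,\be_j^-)\le-c<0$, and all other values of $\cQ$ on pairs of these four vectors are $\oo$.
\end{lem}
\begin{proof}
For $j=1$ everything follows from Lemma~\ref{spec}, since $q(|a_2|+|a_3|)=\oo\|f\|_*$. The map $f\mapsto-\overline{f(-\,\cdot)}$ preserves $\cQ$ and the norms, and it anticommutes with $i$. So for $j=2$ it suffices to treat $\Phi_+$.

Let $\Gamma\coloneqq\sqrt3(e^{-kR}-1)/R$ and $g_+\coloneqq(\partial_1+k/\sqrt3)\Gamma$. Since $\Lambda W=W^3-\frac12W$,
\[
\Phi_+=\partial_1W+\frac{\Im k}{\sqrt3}\,iW-\frac{2\Re k}{\sqrt3}\Lambda W+g_+ .
\]
We have $|\Gamma|\lesssim\min\{\sqrt q,R^{-1}\}$, and $|\partial_R^n\Gamma|\lesssim\min\{qR^{1-n},R^{-1-n}\}$ for $n\ge1$. Thus $|g_+|\lesssim q$, and the $\mathcal K$-components of $g_+$ are $O(q)$. We also get $\|\nabla g_+\|_{L^2}\lesssim q^{3/4}$ and $\|\Phi_+^\natural\|_{L^2}\lesssim q^{1/4}$. This gives the size estimates, because $\mu q^{1/4}=\kappa^{-1/2}q^{3/4}$.

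For a function of $R$, the Laplacian is $\partial_R^2+\frac2R\partial_R+3(R^{-3}\partial_R-R^{-2}\partial_R^2)$. As $k^2=-iq$, we obtain $-\Delta\Gamma=iqWe^{-kR}+O(qR^{-3})$, with the corresponding bound for the gradient of the error. Hence $\|Hg_+-iq\Phi_+\|_{L^{6/5}}\lesssim q$, and
\begin{equation}\label{Qphi}
\cQ(\Phi_+,f)=q(i\Phi_+,g)+4\pi\sqrt3\,qa_2+4\pi q(\Im k)a_3+O(q)\|f\|_* .
\end{equation}

We now pair $\Phi_+$ with the kernel. We have $\int W^2e^{-kR}=12\pi/k+O(1)$, so
\[
\int\Phi_+W=4\pi\sqrt3+O(\sqrt q),\qquad \int\Phi_+\Lambda W=-2\pi\sqrt3+O(\sqrt q).
\]
From $\Gamma=-\sqrt3k+O(qR)$ we get $\int\partial_1\Gamma\,\partial_1W=\frac13\int\Gamma W^5=-4\pi k+O(q)$. Therefore
\[
(i\Phi_+,\Lambda W)=O(\sqrt q),\quad (i\Phi_+,iW)=4\pi\sqrt3+O(\sqrt q),\quad (i\Phi_+,\partial_1W)=4\pi\Im k+O(q).
\]
So the right side of \eqref{Qphi} is $q(i\Phi_+,f)+O(q+q^{3/2}\mu^{-1/2})\|f\|_*$. Since $q^{3/4}\mu^{-1/2}=\kappa^{3/4}\mu=\oo$, this is \eqref{eig}. Lemma~\ref{form} gives the statement for $\cH$.

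By \eqref{eig}, $\cQ(\be_j^\pm,\be_j^\pm)=\oo$. The bound $|g_+|\lesssim q$ gives $\cQ(\cY_\pm,\Phi_+)=O(q)$, so the pairings between $j=1$ and $j=2$ are $\oo$.

The components $a_2,a_3$ of $\Phi_+-\Phi_-$ are $O(q)$. The odd part of $g_+(Y)+\overline{g_+(-Y)}$ is $2i\partial_1\Im\Gamma$. On the shell $|Y|\sim q^{-1/2}$, the function $q^{-1/2}\Im\Gamma$ converges after rescaling to a fixed non-constant radial function that vanishes at infinity. Hence $\|\nabla\partial_1\Im\Gamma\|_{L^2}^2\gtrsim q^{3/2}$. The potential terms are $O(q^2)$, so $\cQ(\be_2^+-\be_2^-,\be_2^+-\be_2^-)\gtrsim1$. This gives $\cQ(\be_2^+,\be_2^-)\le-c$.
\end{proof}

Define
\[
\alpha_j^\pm\coloneqq\mp\omega_j(i\be_j^\mp,f)=\cQ(\be_j^\mp,f)+\oo\|f\|_* .
\]
We write $\alpha^\pm=(\alpha_1^\pm,\alpha_2^\pm)$ and $\alpha=(\alpha^+,\alpha^-)$.

\begin{lem}\label{ode}
For solutions of \eqref{feq}, $|\partial_S\alpha_j^\pm\mp\omega_j\alpha_j^\pm|\lesssim\oo\,\omega_j\|f\|_*+\|\widetilde J\|_*$.
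\end{lem}
\begin{proof}
By Lemma~\ref{modes}, the term $-i\cH f$ produces $\pm\omega_j\alpha_j^\pm+\oo\,\omega_j\|f\|_*$. The term $\lambda\dot\lambda f$ and the derivative of the factor $q^{1/4}$ in $\alpha_2^\pm$ produce $O(\mu^2)\|f\|_*$, and $\mu^2=\oo\,\omega_j$. The antisymmetric operator $\mathcal B$ is supported in $|y|\ge1$. There $\cY_\pm$ and $e^{-kR}$ are rapidly decaying, of size $O(s^\infty)$, and the term $W^3$ of $\Phi_\pm$ contributes $O(q^{3/4}\mu^{5/2})\|f\|_*$.

Finally, $|\partial_S\Phi_\pm|\lesssim\mu^2\sqrt q\,(R^{-1}e^{-\sqrt qR/2}+R^{-3})$. Pairing this with each component of $f$, we find
\[
q^{1/4}|(i\partial_S\Phi_\pm,f)|\lesssim\mu^2(|\log q|+\kappa^{1/4})\|f\|_*=\oo\,q\|f\|_* .\qedhere
\]
\end{proof}

\subsection{Energy estimate}
For constants $\eta\in(0,1)$ and $A>0$, let
\[
\psi\coloneqq1-\chi(2y/\eta),\qquad \cF\coloneqq(\cH f,f)+A\mu^2\int\psi|f|^2 .
\]
The mass term controls the scaling mode. It is cut off near the bubble so that its time derivative does not see the potential.

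\begin{lem}[Coercivity]\label{energy}
For suitable $\eta,A$ and small $s$,
\begin{equation}\label{coer}
|\cF|\lesssim\|f\|_*^2\le C\cF+C|\alpha|^2 .
\end{equation}
For solutions of \eqref{feq},
\begin{equation}\label{dF}
|\partial_S\cF|\lesssim\mu^2\|f\|_*^2+\|f\|_*\|\widetilde J\|_* .
\end{equation}
\end{lem}
\begin{proof}
\textbf{Step 1.} Regard $\cQ$ as a bounded form in the variables $(g,a_2,a_3)$, with norm $\|\cdot\|_0$. By Lemma~\ref{spec}, $\cQ\ge c\|\cdot\|_0^2$ on the codimension two subspace
\[
\Sigma=\{(\nabla g,\nabla W)=0,\ q^{1/4}a_2=q^{3/4}a_3\}.
\]
By Lemma~\ref{modes}, $\cQ\le-c\|\cdot\|_0^2$ on the plane $\Pi$ spanned by $\be_j^++\be_j^-$, $j=1,2$. So $\Sigma$ and $\Pi$ are complementary. If $f$ is $\cQ$-orthogonal to $\Pi$, choose $n\in\Pi$ with $f+n\in\Sigma$. Then
\[
\cQ(f,f)=\cQ(f+n,f+n)-\cQ(n,n)\ge c\|f+n\|_0^2+c\|n\|_0^2\ge\tfrac c2\|f\|_0^2 .
\]
For general $f$, the $\cQ$-orthogonal projection onto $\Pi$ has size $O(|\alpha|)+\oo\|f\|_*$. Hence
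\begin{equation}\label{Qcoer}
\|f\|_0^2\le C\cQ(f,f)+C|\alpha|^2+\oo\|f\|_*^2 .
\end{equation}

\textbf{Step 2.} Let $\mathfrak m=\mu^2\int\psi|f|^2$. On the shell $\eta\le|y|\le2\eta$, $a_1\Lambda W$ is the real radial part of $f-g$. Together with Hardy's inequality this gives, with constants independent of $\eta$,
\[
\mu a_1^2\lesssim\eta\|\nabla g\|_{L^2}^2+\eta^{-1}\mathfrak m,\qquad
\mu^2\|f^\natural\|_{L^2}^2\lesssim\eta\|f\|_*^2+\mathfrak m+\eta^{-1}\mu^3a_3^2 .
\]
Note that $\mu^3a_3^2=\oo\|f\|_*^2$. Combining these bounds with \eqref{Qcoer} and Lemma~\ref{form}, we get
\[
\|f\|_*^2\le C(\cH f,f)+C\eta^{-1}\mathfrak m+C|\alpha|^2+C(\eta+\eta^{-1}\oo)\|f\|_*^2 .
\]
We fix $\eta$ small and then $A$. This proves the second inequality in \eqref{coer}. The first follows from Lemma~\ref{form} and \eqref{hardy}.

\textbf{Step 3.} By density we may assume that $f$ is regular. Then
\[
\partial_S(\cH f,f)=((\partial_S\cH)f,f)+2(\cH f,\mathcal Bf)-2\lambda\dot\lambda(\cH f,f)+2(\cH f,\widetilde J).
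\]
All terms but the second are controlled by Lemma~\ref{form}. On $|y|\ge\eta/2$, the potential of $\cH$ is $\cO(\mu^2)$. Integration by parts gives
\[
|(\cH f,\mathcal Bf)|\lesssim\mu^2\int_{|y|\ge1}\big(|\nabla f|^2+\mu^2|f|^2\big).
\]
Since $\nabla\psi=O(\mu)$ and $\partial_S\psi=O(\mu^2)$, we also have
\[
|\partial_S\mathfrak m|\lesssim\mu^2\int_{|y|\ge\eta/2}\big(|\nabla f|^2+\mu^2|f|^2\big)+\|f\|_*\|\widetilde J\|_* .
\]
Now \eqref{dF} follows from \eqref{hardy}.
\end{proof}

Fix $C_0$ such that $\mu^{-2}\|\widetilde J\|_*\lesssim s^{-C_0}\|J\|_{H^1}$ and $\|\eps\|_{H^1}\lesssim s^{-C_0}\|f\|_*$.

\begin{prop}[Solvability with polynomial loss]\label{linsolve}
Let $N$ be large, and then $t_0$ close to $0$.
\begin{enumerate}
\item Assume $M_J\coloneqq\sup_{[t_0,0)}s^{-N-C_0}\|J\|_{H^1}<\infty$. Then \eqref{lin} has a unique solution with $\alpha^-(t_0)=0$ and $M\coloneqq\sup s^{-N}\|f\|_*<\infty$. It satisfies $M\lesssim M_J$, uniformly in $t_0$.
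\item If, in addition, $\|f\|_*=O(s^n)$ and $\|J\|_{H^1}=O(s^{n+C_0+1})$ for some $n\ge N$, then $\|f\|_*=O(s^{n+c_*})$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Consider first a solution on $[t_0,t_1]$, $t_1<0$, with
\[
\alpha^-(t_0)=0,\qquad f(t_1)\in\operatorname{span}_\R\{\be_1^-,\be_2^-\}.
\]
Let $M$ be the supremum over this interval, and let $\oo_0=|t_0|^{c_*/2}$. For $t_0$ close to $0$ we have $N\mu^2\le\omega_j$. Integrating Lemma~\ref{ode} forward gives $|\alpha^-|\lesssim(\oo_0M+M_J)s^N$. By Lemma~\ref{modes}, $\|f(t_1)\|_*\lesssim|\alpha^-(t_1)|$. Integrating Lemma~\ref{ode} backward then gives the same bound for $\alpha^+$.

We integrate \eqref{dF} from $t_1$, using $\mu^2dS=-2\,ds/s$, and apply \eqref{coer}. This yields
\[
M^2\lesssim(\oo_0M+M_J)^2+N^{-1}M(M+M_J),
\]
with a constant independent of $N$. Hence $M\lesssim M_J$.

For $J=0$, this shows that the linear map $f(t_1)\mapsto\alpha^-(t_0)$ between two-dimensional spaces is injective. So the boundary value problem is solvable for every $J$. A weak limit as $t_1\to0$ gives the solution on $[t_0,0)$. The same estimate applies to any solution on $[t_0,0)$ with $M<\infty$ and $\alpha^-(t_0)=0$, because the terms at $t_1$ tend to zero. This gives uniqueness.

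(2) Since $\exp(-\int_{t_0}^t\omega_j\,dS)=O(s^\infty)$, Lemma~\ref{ode} gives $|\alpha|=O(s^{n+c_*})$. By \eqref{coer} and \eqref{dF},
\[
|s\partial_s\cF|\le C_1|\cF|+O(s^{2n+2c_*}),
\]
with $C_1$ independent of $n$ and $N$. We may assume $2N>C_1$, so that $s^{-C_1}\cF\to0$. Gronwall's inequality from $s=0$ gives $\cF=O(s^{2n+2c_*})$, and \eqref{coer} concludes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We use the dual local smoothing estimate \cite{CS,Sj,Ve}. If $J$ is supported in a fixed ball and $|t|\le1$, then
\begin{equation}\label{smoothing}
\Big\|\int_t^0e^{i(t-t')\Delta}J(t')\,dt'\Big\|_{H^{\sigma+1/2}}\lesssim\|J\|_{L^2([t,0);H^\sigma)} .
\end{equation}
Recall that $U$ is supported in $|x|\le2\rho_0$, and that each of its spatial derivatives is bounded by a power of $s^{-1}$.

\begin{proof}[Proof of Theorem~\ref{main}]
\textbf{Step 1. Existence.} Write \eqref{lin} as a Duhamel integral from $t=0$, and apply \eqref{smoothing} twice to $F'(U)\eps$. After enlarging $C_0$, we obtain for large $n$
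\begin{equation}\label{H2}
\|f\|_*+\|J\|_{H^2}\lesssim s^n\quad\Longrightarrow\quad\|\eps\|_{H^2}\lesssim s^{n-C_0}.
\end{equation}
The function $u=U+\eps$ solves the equation in \eqref{NLS} if and only if $\eps$ solves \eqref{lin} with
\[
J=J(\eps)\coloneqq-\Psi(U)-\big(F(U+\eps)-F(U)-F'(U)\eps\big).
\]
Since $H^2$ is an algebra, we may also assume that, on the unit ball of $H^2$,
\[
\|J(\eps)-J(\eps')\|_{H^2}\lesssim s^{-C_0}(\|\eps\|_{H^2}+\|\eps'\|_{H^2})\|\eps-\eps'\|_{H^2}.
\]
Fix $N\ge4C_0+1$ large, and recall that $\|\Psi(U)\|_{H^2}=O(s^\infty)$. By Proposition~\ref{linsolve}(1) and \eqref{H2}, for $t_0$ close to $0$, solving \eqref{lin} with source $J(\eps)$ is a contraction on the set
\[
\{\eps\in C([t_0,0);H^2):\ \|\eps(t)\|_{H^2}\le s^{N-C_0}\}.
\]
Let $\eps$ be its fixed point.

\textbf{Step 2. Smoothness.} Suppose that $\|f\|_*=O(s^n)$ and $\|\eps\|_{H^2}=O(s^{n-C_0})$ for some $n\ge N$. Then $\|J(\eps)\|_{H^2}=O(s^{n+C_0+1})$. By Proposition~\ref{linsolve}(2) and \eqref{H2}, both bounds hold with $n+c_*$ in place of $n$. Hence $\|\eps\|_{H^2}=O(s^\infty)$.

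Assume now that $\|\eps\|_{H^\sigma}=O(s^\infty)$ for some $\sigma\ge2$. The function $\Psi(U)+F(U+\eps)-F(U)-F(\eps)$ is supported in $|x|\le2\rho_0$ and is $O(s^\infty)$ in $H^\sigma$. By \eqref{smoothing},
\[
\eps(t)=\eps_1(t)-i\int_t^0e^{i(t-t')\Delta}F(\eps(t'))\,dt',\qquad \|\eps_1\|_{H^{\sigma+1/2}}=O(s^\infty).
\]
For $z\in\R^3$ we have
\[
\|F(\eps(\cdot+z))-F(\eps)\|_{H^\sigma}\lesssim\|\eps\|_{H^\sigma}^4\|\eps(\cdot+z)-\eps\|_{H^\sigma}.
\]
Gronwall's inequality gives $\|\eps(\cdot+z)-\eps\|_{H^\sigma}\le|z|^{1/2}O(s^\infty)$, uniformly in $z$. Therefore $\|\eps\|_{H^{\sigma+1/4}}=O(s^\infty)$. By induction, $\eps=O(s^\infty)$ in every $H^\sigma$, and $u=U+\eps\in C([t_0,0);H^\infty)$.

\textbf{Step 3. Asymptotics.} By \eqref{sizes},
\[
s\mu=s^{2\nu}(1+o(1))=|t|^\nu(1+o(1)),\qquad \gamma\to0,\qquad X=(\xi_0+o(1))\sqrt{|t|}.
\]
Also $\|\nabla_y(C-Q)\|_{L^2}\lesssim s^m$. Hence $s^{-1/2}C-W_{|t|^\nu,X(t)}\to0$ in $\dot H^1$, while $s^{-1/2}C\to0$ in $L^2$.

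Let $U_{\rm reg}\coloneqq U-s^{-1/2}C$. It is supported in $|x|\le2\rho_0$. By \eqref{ansatz} and Proposition~\ref{approx},
\[
|U_{\rm reg}|+|\nabla_xU_{\rm reg}|\le C'|x|+C_{\rho_0}s,
\]
with $C'$ independent of $\rho_0$. On compact sets away from $x=0$, and for small $s$, we have $U_{\rm reg}=U$ with all spatial derivatives bounded. By the equation, the same is true of $\partial_tU$. So $U_{\rm reg}(t)$ converges there in $C^\infty$ to a function $u^*$, and it converges in $H^1$ by dominated convergence. This proves the two limits in (2). The bound by $\delta^*$ follows by taking $\rho_0$ small and then $t_0$ close to $0$.

Letting $t\to0$ in \eqref{ansatz}, we find $u^*(x)=\mathfrak B(0,x)+O(|x|^{\nu-1-\delta})$, where $\nu-1-\delta>2$. By \eqref{rec}, $B_1(0,0)=\frac14(\xi_0^2-2i)$. This proves (3).

Finally, $u(t)$ has no limit in $\dot H^1$ as $t\to0$, so the solution blows up there. Translating time by $T\coloneqq-t_0$ completes the proof.
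\end{proof}

\begin{thebibliography}{99}
\bibitem{BE} G. Bianchi and H. Egnell, A note on the Sobolev inequality, \emph{J. Funct. Anal.} 100 (1991), 18--24.
\bibitem{CW} T. Cazenave and F. B. Weissler, The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$, \emph{Nonlinear Anal.} 14 (1990), 807--836.
\bibitem{CH} P.-H. Chung and D. Han, Threshold scattering for the three-dimensional focusing energy-critical nonlinear Schr\"odinger equation, arXiv:2610.10658.
\bibitem{CS} P. Constantin and J.-C. Saut, Local smoothing properties of dispersive equations, \emph{J. Amer. Math. Soc.} 1 (1988), 413--439.
\bibitem{DFT} G. F. Dell'Antonio, R. Figari and A. Teta, Schr\"odinger equation with moving point interactions in three dimensions, \emph{CMS Conf. Proc.} 28 (2000), 99--113.
\bibitem{DM} T. Duyckaerts and F. Merle, Dynamic of threshold solutions for energy-critical NLS, \emph{Geom. Funct. Anal.} 18 (2009), 1787--1840.
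\bibitem{JKKK} U. Jeong, K. Kim, T. Kim and S. Kwon, Classification of single-bubble blow-up solutions for Calogero--Moser derivative nonlinear Schr\"odinger equation, arXiv:2601.07410.
\bibitem{Kad} I. Kadar, Smooth finite time singularity formation without quantization, arXiv:2603.14985.
\bibitem{KM} C. E. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case, \emph{Invent. Math.} 166 (2006), 645--675.
\bibitem{Kim} T. Kim, Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schr\"odinger equation, arXiv:2610.26127.
\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, Slow blow-up solutions for the $H^1(\R^3)$ critical focusing semilinear wave equation, \emph{Duke Math. J.} 147 (2009), 1--53.
\bibitem{McO} R. C. McOwen, The behavior of the Laplacian on weighted Sobolev spaces, \emph{Comm. Pure Appl. Math.} 32 (1979), 783--795.
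\bibitem{Miz} N. Mizoguchi, Rate of type II blowup for a semilinear heat equation, \emph{Math. Ann.} 339 (2007), 839--877.
\bibitem{NR} K. Nakanishi and T. Roy, Global dynamics above the ground state for the energy-critical Schr\"odinger equation with radial data, \emph{Commun. Pure Appl. Anal.} 15 (2016), 2023--2058.
\bibitem{OP} C. Ortoleva and G. Perelman, Nondispersive vanishing and blow up at infinity for the energy critical nonlinear Schr\"odinger equation in $\R^3$, \emph{Algebra i Analiz} 25 (2013), 162--192.
\bibitem{Rey} O. Rey, The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent, \emph{J. Funct. Anal.} 89 (1990), 1--52.
\bibitem{Sch} T. Schmid, Blow up dynamics for the 3D energy-critical nonlinear Schr\"odinger equation, \emph{Calc. Var. Partial Differential Equations} 65 (2026), Paper No. 69.
\bibitem{Sj} P. Sj\"olin, Regularity of solutions to the Schr\"odinger equation, \emph{Duke Math. J.} 55 (1987), 699--715.
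\bibitem{SZ} Q. Su and Z. Zhao, Scattering below the ground state for the three-dimensional focusing energy-critical NLS, arXiv:2609.30228.
\bibitem{Ve} L. Vega, Schr\"odinger equations: pointwise convergence to the initial data, \emph{Proc. Amer. Math. Soc.} 102 (1988), 874--878.
\end{thebibliography}

\end{document}
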